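\documentclass[oneside]{amsart}
\usepackage{amscd,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{C}P(2)}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\px}{\frac{\partial}{\partial x}}
\newcommand{\py}{\frac{\partial}{\partial y}}
\newcommand{\cqd}{\ \hfill\rule[-1mm]{2mm}{2mm}\medskip}
\newcommand{\pf}{\noindent{\it Proof}: }

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\begin{document}

\title{Invariant Algebraic Curves of Bounded Degree and Darboux Integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a polynomial vector field of degree $d$ on the complex plane with more than $c\,(d+(dn)^{2/3}+n^{4/3})$ irreducible invariant algebraic curves of degree at most $n$ has a rational first integral, where $c$ is an absolute constant. Nothing is assumed about the singular points. When they are non--degenerate, $c\,(d+n)$ curves suffice. As a consequence, the total order of reducibility of a pencil of plane curves of degree $n$ is $O(n^{4/3})$.
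\end{abstract}

\section{Introduction}\label{s1}

How many invariant algebraic curves does a polynomial vector field of degree $d$ need in order to be integrable? Darboux \cite{D} gave the first answer in 1878, by observing that their cofactors lie in a vector space of dimension $d(d+1)/2$. A century later Jouanolou \cite{J} showed that $d(d+1)/2+2$ irreducible invariant curves force a rational first integral.

Later work has refined both sides of this count. Chavarriga, Llibre and Sotomayor \cite{CLS} lowered the dimension by using singular points which lie off the curves, and Ch\`eze \cite{Ch} by using the Newton polygon of the vector field. Multiplicities were brought in by Llibre and Pereira \cite{LP}, and developed by Christopher, Llibre and Pereira \cite{CLP} and by Llibre and Zhang \cite{LZ}. For an arbitrary vector field, the threshold in all these results is still quadratic in $d$.

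A second kind of criterion takes into account a bound $n$ for the degrees of the curves. Art\'es, Gr\"unbaum and Llibre \cite{AGL} proved that a finite set of invariant straight lines has at most $3d-1$ elements. Using extactic curves, Pereira \cite{P} showed that in the absence of a rational first integral the invariant curves of degree at most $n$ have total degree at most about $dn^4/8$. In particular there are at most about $dn^3/8$ of degree $n$. The Integrability Theorem of Llibre and Pereira \cite[Theorem 4]{LP} gathers the two kinds of criteria, as its statements (a) and (b). To our knowledge these orders of magnitude have not been lowered since.

In this paper we lower them. Consider $k$ distinct irreducible invariant curves of degree at most $n$, with total degree $T$. Our main result, Theorem \ref{main}, gives an absolute constant $c$ such that the quotient of two of these curves is a rational first integral as soon as
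\[
 k>c\left(d+(dn)^{2/3}+n^{4/3}\right) \qquad\mbox{or}\qquad T>c\left(d\log (2n)+d^{2/3}n^{5/3}+n^{7/3}\right).
\]
The first threshold is $O(d)$ for $n\le\sqrt d$, which is the optimal order. It is $O(d^{4/3})$ for $n\le d$, and it remains $o(d^2)$ as long as $n=o(d^{3/2})$. The second one replaces $dn^4/8$. If the singular points are non--degenerate, the conditions can be weakened to $k>c(d+n)$ or $T>c(d+n^2)$. For curves counted with multiplicity we prove a weaker but explicit result, Theorem \ref{mult}, in which $dn^4/8$ becomes about $4dn^2$. For curves of unrestricted degree we do not improve on Jouanolou's bound.

Theorem \ref{main} also gives information about integrable vector fields. Ruppert \cite{R} proved that a pencil of plane curves of degree $n$ with irreducible general member has at most $n^2-1$ reducible members. Lorenzini \cite{Lo} and Vistoli \cite{V} obtained the same bound for the total order of reducibility, which counts the components of these members. Its optimality is asked about in \cite{V,AHS}; see the discussion by Bus\'e and Ch\`eze \cite{BC}. For the number of reducible members, as opposed to the number of their components, Cogolludo and Libgober \cite{CoL} give a linear bound by means of Euler characteristics, and Suluyer \cite{Su} uses that method for pencils with $n^2$ distinct base points. We show that the total order of reducibility is $O(n^{4/3})$, whatever the base points are.

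Our proof does not count cofactors. We blow up the plane until the curves are disjoint. In that situation curves of self--intersection zero are fibres of one map, an idea found in a more general form in Totaro's paper \cite{To}, and we need a quantitative substitute for this fact. Bogomolov's theorem, a standard tool in the birational theory of foliations \cite{Br}, shows that the self--intersections are small on average. This yields two curves whose quotient has very low degree on the others. The Castelnuovo--Severi inequality then forces the quotient to be constant on many of them, and hence to be a first integral.
\[
\begin{CD}
\fbox{Many invariant curves} @>\mbox{\tiny Proposition \ref{key}}>> \fbox{Small self--intersections}\\
@V\mbox{\tiny Theorem \ref{main}}VV @VV\mbox{\tiny Lemma \ref{orth}}V\\
\fbox{\bf Rational first integral} @<<\mbox{\tiny Proposition \ref{quot}}< \fbox{A quotient of low degree}
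\end{CD}
\]

Section \ref{s2} fixes the notation and states the classical theorems that we use. In Section \ref{s3} we attach numerical invariants to a family of invariant curves. Section \ref{s4} estimates them by means of the singular points of the vector field. The integrability theorem and its application to pencils are proved in Section \ref{s5}. Multiplicities are treated in Section \ref{s6}, and Section \ref{s7} discusses what remains open.

\tableofcontents

\section{Preliminaries}\label{s2}

\subsection{Vector fields and foliations}

A polynomial vector field $X=a\px+b\py$ has degree $d=\max(\deg a,\deg b)$. We always take $a$ and $b$ coprime. Then $X$ defines a foliation of $\CP$ with isolated singular points, of degree $d$ or $d-1$. Our bounds increase with $d$, so it is enough to prove them for foliations. Those of degree $0$ are pencils of lines, and we leave them aside.

Let $\F$ be a foliation with isolated singular points on a smooth projective surface $S$. We write $N_\F$ for its normal class and $K_\F=K_S+N_\F$ for its cotangent class. The Milnor number $\mu_q$ at a singular point $q$ is the colength of the ideal generated by the two components of a local generator of $\F$. The point is {\it non--degenerate} if $\mu_q=1$. The following facts can be found in \cite[Chapter 2]{Br}.
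\begin{itemize}
\item $\sum_q\mu_q=c_2(S)+K_\F\cdot N_\F$.
\item If $\F$ has degree $d$ on $\CP$ and $H$ is the class of a line, then $N_\F=(d+2)H$ and $K_\F=(d-1)H$. Hence $\sum_q\mu_q=d^2+d+1$.
\item After the blow--up of a singular point $p$, with exceptional curve $E$, the new normal class is the pull--back of $N_\F$ minus $\ell_pE$, for an integer $\ell_p\ge1$.
\end{itemize}

\subsection{Invariant algebraic curves}

A foliation of degree $d$ of $\CP$ is given by a homogeneous vector field of degree $d$ on $\C^3$. The derivative along it of the equation $f$ of an invariant curve is $L_ff$, where the cofactor $L_f$ is a form of degree $d-1$. If $f$ and $f'$ are invariant and have the same degree, we put $u=f/f'$ and $L_u=L_f-L_{f'}$. In a chart, $L_u=Y(u)/u$ for a local generator $Y$ of the foliation. Thus $u$ is a first integral if, and only if, $L_u=0$.

\begin{definition}\rm
Let $C$ be an irreducible curve of geometric genus $g$, invariant by a foliation $\F$ on a smooth projective surface. We put $z(C)=K_\F\cdot C+2-2g$.
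\end{definition}

\begin{lemma}\label{zeros}
The number $z(C)$ is at least the number of singular points of $\F$ on $C$, and at most $\sum_q \mathrm{mult}_q(C)\,\mu_q$.
\end{lemma}

\pf Let $\sigma(\tau)$ be a primitive parametrization of a branch of $C$ at a point $q$, of multiplicity $r$, and let $Y$ be a local generator of $\F$. Write $Y\circ\sigma=\phi\,\sigma'$. The functions $\phi$ define a section of the tensor product of $K_\F$ with the tangent bundle of the normalization of $C$. So $z(C)$ is the sum of their orders.

At a regular point of $\F$ this order is zero. At a singular point, the ideal of the components of $Y$ lies between $\mathfrak m_q^{\mu_q}$ and $\mathfrak m_q$. Hence the order of $Y\circ\sigma$, which is $\mathrm{ord}\,\phi+r-1$, lies between $r$ and $r\mu_q$. This gives $1\le\mathrm{ord}\,\phi\le r\mu_q$. \cqd

\subsection{Two classical theorems}

For the first one see \cite[Corollary 6.9]{EV}, and for the second \cite[Section 3.11]{St}.

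\begin{theorem}[Bogomolov]\label{bog}
Let $D$ be a divisor with simple normal crossings on a smooth complex projective surface $S$. Every invertible subsheaf of $\Omega^1_S(\log D)$ has Kodaira dimension at most $1$.
\end{theorem}

If $D$ is smooth and invariant by $\F$, then $N_\F^*\otimes\mathcal O(D)$ is such a subsheaf. Therefore the class $D-N_\F$ is not big.

\begin{theorem}[Castelnuovo--Severi]\label{cs}
If the function field of a curve of genus $g$ is generated by two functions of degrees $e_1$ and $e_2$, then $g\le(e_1-1)(e_2-1)$.
\end{theorem}

\section{Families of invariant algebraic curves}\label{s3}

From now on $\F$ is a foliation of $\CP$ of degree $d\ge1$, and $n$ is a positive integer.

\subsection{Paired families}

\begin{definition}\rm
A {\it paired family} is a non--empty finite set of distinct irreducible invariant curves $C_i=\{f_i=0\}$, of degrees $n_i\le n$, divided into pairs of curves of equal degree. We denote by $P$ the number of pairs and by $g_i$ the geometric genus of $C_i$. We also put
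\[
 T=\sum_i n_i,\qquad \gamma_i=2g_i-2+3n_i,\qquad \gamma=\sum_i\gamma_i .
\]
\end{definition}

Note that $T\le2nP$. From $0\le 2g_i\le(n_i-1)(n_i-2)$ we get $n_i\le\gamma_i\le n_i^2$, and from Lemma \ref{zeros} we get $\gamma_i\le(d+2)n_i$. Hence
\begin{equation}\label{gam}
 T\le\gamma\le T\min(n,d+2).
\end{equation}

Let $D=\sum C_i$. Blow up the singular points of $D$, and then those of its strict transforms, until the strict transform $\tilde D=\sum\tilde C_i$ is smooth. Call $S$ the resulting surface. The $\tilde C_i$ are smooth and pairwise disjoint.

Let $\B$ be the set of centres, infinitely near points included. For $p\in\B$, let $E_p$ be the total transform on $S$ of the exceptional curve of $p$, and let $m_{ip}$ be the multiplicity at $p$ of the strict transform of $C_i$. The $E_p$ are effective, $E_p^2=-1$, and they are orthogonal to each other and to $H$. The class of $\tilde C_i$ is $n_iH-\sum_p m_{ip}E_p$. We put
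\[
 m_p=\sum_i m_{ip}\ge2,\qquad s=\sum_p m_p,\qquad \delta_i=-\tilde C_i^{\,2},\qquad \delta=\sum_i\delta_i=-\tilde D^2 .
\]
The disjointness of the $\tilde C_i$ and the adjunction formula give
\begin{equation}\label{int}
 \sum_p m_{ip}m_{jp}=n_in_j\ \ (i\ne j),\qquad \sum_p m_{ip}^2=n_i^2+\delta_i,\qquad \sum_p m_p^2=T^2+\delta,\qquad s=\gamma+\delta .
\end{equation}

\begin{definition}\rm
To a pair $\alpha=(C_i,C_{i'})$ we attach the rational function $u_\alpha=f_i/f_{i'}$ and the vector $\lambda_\alpha\in\Z^{\B}$ with coordinates $\lambda_{\alpha p}=m_{ip}-m_{i'p}$.
\end{definition}

The divisor of $u_\alpha$ on $S$ is $\tilde C_i-\tilde C_{i'}+\sum_p\lambda_{\alpha p}E_p$. The next lemma is immediate from (\ref{int}).

\begin{lemma}\label{orth}
The vectors $\lambda_\alpha$ are pairwise orthogonal for the Euclidean product, and $|\lambda_\alpha|^2=\delta_i+\delta_{i'}$. In particular $\delta=\sum_\alpha|\lambda_\alpha|^2\ge0$ and $\sum_i n_i\delta_i\ge0$.
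\end{lemma}

\begin{lemma}\label{light}
Suppose $T\ge80n$, and call a point $p\in\B$ {\rm light} if $m_p\le T/(10n)$. Then the sum of $m_p$ over the light points is at most $5\delta/4$, and at most $10ns/T$ points are not light.
\end{lemma}

\pf By (\ref{int}) we have $\sum_p m_{ip}m_p=n_iT+\delta_i$. Expanding the squares and using Lemma \ref{orth},
\[
 \sum_{i,p}\left(m_{ip}-\frac{n_im_p}{T}\right)^2=\delta-\frac2T\sum_i n_i\delta_i+\frac{\delta}{T^2}\sum_i n_i^2\le\left(1+\frac nT\right)\delta\le\frac{81}{80}\,\delta .
\]
If $p$ is light then $0\le n_im_p/T\le1/10$. Since $m_{ip}$ is a non--negative integer, the corresponding square is at least $81m_{ip}/100$. This proves the first claim. The second follows from $\sum_p m_p=s$. \cqd

\subsection{The quotient of a pair}

\begin{definition}\rm
A paired family is {\it balanced} if $\sum_{j\in J}\gamma_j\le\gamma/2$ for every set $J$ of its curves with total degree at most $d+2n$.
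\end{definition}

\begin{lemma}\label{bal}
Let $r=\lceil\log_2(2n)\rceil$. A paired family of total degree $T_0\ge4r(d+2n)$ contains a balanced paired family of total degree at least $T_0/2$.
\end{lemma}

\pf If the family is not balanced, remove a set $J$ which violates the condition, together with the partners of its curves. The total degree drops by at most $2(d+2n)$, and $\gamma$ drops to less than half its value. If this could be done $r$ times, we would be left with $T\ge T_0/2$ and $\gamma<2^{-r}nT_0\le T_0/2$, against (\ref{gam}). So the process stops earlier. \cqd

\begin{proposition}\label{quot}
Let $\alpha$ be a pair of a balanced family. If $u_\alpha$ is not a first integral, then
\[
 \gamma\le3n\sum_p\lambda_{\alpha p}^2\,m_p .
\]
\end{proposition}

\pf Write $u=u_\alpha$. Let $J$ consist of the two curves of $\alpha$ and of the other curves of the family on which $u$ is constant. The latter are components of $\{L_u=0\}$, and $L_u$ is a non--zero form of degree $d-1$. Hence $J$ has total degree at most $d+2n$.

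For $j\notin J$, let $e_j\ge1$ be the degree of $u$ on $\tilde C_j$. This curve does not meet the strict transforms of the curves of $\alpha$. So the divisor of $u$ on it is cut out by $\sum_p\lambda_{\alpha p}E_p$. Each $E_p$ cuts out an effective divisor of degree $m_{jp}$. Counting zeros and poles,
\[
 2e_j\le\sum_p|\lambda_{\alpha p}|\,m_{jp}.
\]
A general fibre of $u$ on $\tilde C_j$ consists of $e_j$ points with distinct images in $\CP$. The projection from a general point of $\CP$ has degree $n_j$ on $C_j$ and separates these points. Therefore this projection and $u$ generate the function field of $C_j$. By Theorem \ref{cs},
\[
 \gamma_j\le2(e_j-1)(n_j-1)+3n_j-2\le3ne_j .
\]
Summing over $j\notin J$, and using that the family is balanced, we get $\gamma/2\le(3n/2)\sum_p|\lambda_{\alpha p}|m_p$. Finally $|\lambda_{\alpha p}|\le\lambda_{\alpha p}^2$, because these numbers are integers. \cqd

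\section{The singular points of the foliation}\label{s4}

\subsection{Arbitrary singular points}

Fix an integer $R_0$ with $1+\frac12+\cdots+\frac1{R_0}\ge120$, and put $c_0=240R_0$.

Given a paired family and an integer $R\ge1$, let $\B'=\{p\in\B : m_p>R\}$. Multiplicities do not increase under blow--up, so $\B'$ contains the predecessors of each of its points. Blowing up $\B'$ gives a surface $S'$ between $S$ and $\CP$. Let $\F'$ and $C_i'$ be the transforms of $\F$ and $C_i$ on $S'$, and put $z_i=z(C_i')\ge0$ and $z=\sum_i z_i$.

\begin{proposition}\label{key}
If $T\ge c_0(d+n)$, then $R$ can be chosen so that
\[
 \delta+z\le c_0\,\frac{d+n}{T}\,\gamma .
\]
\end{proposition}

\pf We divide the proof into four steps.

\medskip\noindent{\it Step 1: the choice of $R$.} Let $\beta(R)$ be the number of points of $\B$ with $m_p>R$. By Lemma \ref{light},
\[
 \sum_{R=1}^{R_0}\beta(R)\le\sum_p\min(m_p,R_0)\le\frac54\,\delta+\frac{10R_0ns}{T}.
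\]
By the definition of $R_0$, we can fix $R\le R_0$ such that $\beta=\beta(R)$ satisfies
\begin{equation}\label{e1}
 R\beta\le\frac1{120}\left(\frac54\,\delta+\frac{10R_0ns}{T}\right).
\end{equation}
Let $\beta_0$ be the number of points of $\B\setminus\B'$. These points are light, since $R_0\le T/(10n)$, and they have $m_p\ge2$. Hence
\begin{equation}\label{e2}
 \beta_0\le\frac58\,\delta .
\end{equation}

\noindent{\it Step 2: the Milnor numbers on $S'$.} Each $p\in\B$ is a singular point of an invariant curve. So it is a singular point of the transformed foliation, and $\ell_p\ge1$. Put $l_p=\ell_p$ for $p\in\B'$ and $l_p=1$ for $p\in\B\setminus\B'$, and define
\[
 N=(d+2)H-\sum_{p\in\B}l_pE_p,\qquad \Lambda=\sum_{p\in\B'}(l_p+1).
\]
The pull--back of $K_{\F'}$ to $S$ is $(d-1)H-\sum_{p\in\B'}(l_p-1)E_p=K_S+N$. By adjunction,
\begin{equation}\label{e3}
 z=N\cdot\tilde D-\tilde D^2=N\cdot\tilde D+\delta .
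\end{equation}
Let $M\ge0$ be the sum of the Milnor numbers of $\F'$. Since $c_2(S')=3+\beta$,
\begin{equation}\label{e4}
 M=d^2+d+1-\sum_{p\in\B'}(l_p^2-l_p-1)=N^2+\beta_0+\Lambda-3(d+1).
\end{equation}
The curve $\sum C_i'$ has multiplicity at most $R$ at every point of $S'$. So Lemma \ref{zeros} gives
\begin{equation}\label{e5}
 z\le RM .
\end{equation}

\noindent{\it Step 3: two quadratic inequalities.} Let $\tilde\F$ be the transform of $\F$ on $S$. By Theorem \ref{bog}, the class
\[
 \tilde D-N_{\tilde\F}=(\tilde D-N)+\sum_p(\ell_p-l_p)E_p
\]
is not big. The last sum is effective, so $\tilde D-N$ is not big either. As $(\tilde D-N)\cdot H=T-d-2>0$, the Riemann--Roch theorem forces $(\tilde D-N)^2\le0$. By (\ref{e3}), this says that $\delta\le2z-N^2$. Moreover $-N^2\le\beta_0+\Lambda$ by (\ref{e4}). Using (\ref{e2}) and (\ref{e5}) we obtain
\begin{equation}\label{e6}
 \frac38\,\delta\le2RM+\Lambda .
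\end{equation}

Now put $t=(d+2)/T$ and $y_p=l_p-tm_p$. Then $N-t\tilde D=-\sum_p y_pE_p$. Taking squares and using (\ref{e3}),
\[
 N^2=2tz-(2t-t^2)\,\delta-\sum_p y_p^2\le2tz-\sum_p y_p^2 .
\]
Substituting in (\ref{e4}),
\[
 M+\Lambda\le2tz+\sum_{p\in\B\setminus\B'}(1-y_p^2)+\sum_{p\in\B'}(2l_p+2-y_p^2).
\]
A term of the first sum is at most $2tm_p$. A term of the second sum equals $2tm_p+3-(y_p-1)^2$. Hence $M+\Lambda\le2tz+2ts+3\beta$. Since $2tR\le1/2$, inequality (\ref{e5}) gives $2tz\le M/2$. Therefore
\begin{equation}\label{e7}
 M+2\Lambda\le4ts+6\beta .
\end{equation}

\noindent{\it Step 4: conclusion.} Put $\varepsilon=12R_0(d+n)/T$, so that $\varepsilon\le1/20$. From (\ref{e7}), (\ref{e1}) and $d+2\le3d$ we get
\[
 R(M+2\Lambda)\le4R_0ts+\frac{\delta}{16}+\frac{R_0ns}{2T}\le\frac{\delta}{16}+\varepsilon s .
\]
Then (\ref{e6}) gives $\frac38\delta\le\frac18\delta+2\varepsilon s$, that is, $\delta\le8\varepsilon s$. Next (\ref{e5}) gives $z\le\frac32\varepsilon s$. Finally $\delta\le s/2$, so $s=\gamma+\delta\le2\gamma$. Altogether $\delta+z\le19\varepsilon\gamma\le c_0(d+n)\gamma/T$. \cqd

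\subsection{Non--degenerate singular points}

In this case the cofactor provides a stronger substitute for Proposition \ref{quot}. As in \cite{CLS}, we use the vanishing of cofactors at singular points. Here, however, the points may lie on the curves.

\begin{proposition}\label{nd}
Suppose that all the singular points of $\F$ in $\CP$ are non--degenerate. Let $\alpha=(C_i,C_{i'})$ be a pair such that $u_\alpha$ is not a first integral. Then, for any choice of $R$,
\[
 |\lambda_\alpha|^2+z_i+z_{i'}\ge d+2 .
\]
\end{proposition}

\pf Write $u=u_\alpha$. Call a singular point $p\in\CP$ {\it special} if $\lambda_{\alpha q}\ne0$ for some $q\in\B$ equal or infinitely near to $p$, or if some singular point of $\F'$ above $p$ lies on $C_i'\cup C_{i'}'$. By Lemma \ref{zeros}, there are at most $|\lambda_\alpha|^2+z_i+z_{i'}$ special points.

We claim that $L_u(p)=0$ if $p$ is singular and not special. Let $\Phi\subset S'$ be the fibre over $p$. Near $\Phi$, the divisor of $u$ is $C_i'-C_{i'}'$. A local generator $Y$ of $\F$ at $p$ lifts to a holomorphic vector field $Y'$ near $\Phi$, because all the centres are singular points. It suffices to find a zero $q\in\Phi$ of $Y'$ outside $C_i'\cup C_{i'}'$, for then $L_u(p)=(Y'(u)/u)(q)=0$.

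If $Y'$ vanishes along a curve of $\Phi$, we take a general point of that curve. Otherwise $Y'$ generates $\F'$ near $\Phi$. It has a zero on $\Phi$, since either $\Phi=\{p\}$ or $Y'$ is tangent to the last exceptional curve created over $p$, which is a projective line. This zero is a singular point of $\F'$, so it lies outside $C_i'\cup C_{i'}'$. The claim is proved.

The $d^2+d+1$ singular points are common zeros of the three coefficients of a $1$--form defining $\F$. These are forms of degree $d+1$ without common factor. A general linear combination of them has no factor in common with $L_u\ne0$. By B\'ezout's theorem, $L_u$ vanishes at no more than $d^2-1$ singular points. So at least $d+2$ points are special. \cqd

\section{Darboux Integrability}\label{s5}

\begin{theorem}[{\bf Integrability Theorem}]\label{main}
There is an absolute constant $c$ with the following property. Let $\F$ be a foliation of $\CP$, or a polynomial vector field on $\C^2$, of degree $d\ge1$. Let $f_1,\ldots,f_k$ be distinct irreducible invariant algebraic curves of degree at most $n$. In each of the following cases, some quotient $f_i/f_j$ with $i\ne j$ and $\deg f_i=\deg f_j$ is a rational first integral.
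\begin{itemize}
\item[(a)] The singular points are arbitrary, and one of these inequalities holds:
 \begin{itemize}
 \item[(a.1)] $\sum_j\deg f_j>c\,\big(d\log(2n)+d^{2/3}n^{5/3}+n^{7/3}\big)$;
 \item[(a.2)] $k>c\,\big(d+(dn)^{2/3}+n^{4/3}\big)$.
 \end{itemize}
\item[(b)] All the singular points in $\CP$ are non--degenerate, and one of these inequalities holds:
 \begin{itemize}
 \item[(b.1)] $\sum_j\deg f_j>c\,(d+n^2)$;
 \item[(b.2)] $k>c\,(d+n)$.
 \end{itemize}
\end{itemize}
\end{theorem}

\pf Suppose that no such quotient is a first integral. We bound $\sum_j\deg f_j$ and $k$ from above; all the implied constants are absolute. After discarding at most one curve of each degree, the remaining curves can be paired. Their total degree $T_0$ is at least $\sum_j\deg f_j-n^2$, so for (a.1) and (b.1) it is enough to bound $T_0$.

\medskip\noindent(a.1) We may assume that $T_0\ge2c_0(d+n)$ and $T_0\ge4\lceil\log_2(2n)\rceil(d+2n)$, since otherwise $T_0=O((d+n)\log(2n))$. By Lemma \ref{bal}, there is a balanced subfamily of total degree $T\ge T_0/2$. We use the notation of Section \ref{s3} for this subfamily.

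By Proposition \ref{quot}, no $\lambda_\alpha$ is zero. Since $\sum_\alpha|\lambda_\alpha|^2=\delta$, the set $A$ of pairs with $|\lambda_\alpha|^2\le2\delta/P$ has at least $P/2$ elements. Put $w_p=\sum_{\alpha\in A}\lambda_{\alpha p}^2$. The $\lambda_\alpha$ are orthogonal, so Bessel's inequality, applied to the coordinate vector of $p$, gives
\[
 \sum_\alpha\frac{\lambda_{\alpha p}^2}{|\lambda_\alpha|^2}\le1 .
\]
Hence $w_p\le2\delta/P$. As $\sum_p w_p\le\delta$, it follows that $\sum_p w_p^2\le2\delta^2/P$.

By Proposition \ref{key} and (\ref{gam}) we have $\delta\le\gamma\le T^2$. Then (\ref{int}) gives $\sum_p m_p^2\le2T^2$. Summing Proposition \ref{quot} over $A$ and applying the Cauchy--Schwarz inequality,
\[
 \frac P2\,\gamma\le3n\sum_p w_pm_p\le\frac{6nT\delta}{\sqrt P}.
\]
Using Proposition \ref{key} once more,
\[
 P^{3/2}\le12\,n\,\frac{T\delta}{\gamma}\le12\,c_0\,n(d+n).
\]
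Therefore $T_0\le4nP=O(d^{2/3}n^{5/3}+n^{7/3})$.

\medskip\noindent(b.1) We may assume that $T_0\ge c_0(d+n)$, and we work with the whole paired family, so that $T=T_0$. Sum Proposition \ref{nd} over the pairs. By Proposition \ref{key} and (\ref{gam}),
\[
 P(d+2)\le\delta+z\le c_0(d+n)\min(n,d+2)\le2c_0\,n(d+2).
\]
Hence $T_0\le2nP\le4c_0n^2$.

\medskip\noindent(a.2) and (b.2) For $0\le h\le\lceil\log_2n\rceil$, let $k_h$ be the number of the given curves with degree in $(2^{h-1},2^h]$. Their total degree is at least $2^{h-1}k_h$. Apply the bounds just proved to these curves, with $2^h$ in place of $n$. In general we get
\[
 k_h=O\big((h+1)2^{-h}d+(2^hd)^{2/3}+2^{4h/3}\big),
\]
and in the non--degenerate case $k_h=O(2^{-h}d+2^h)$. Summing over $h$ finishes the proof. \cqd

\begin{example}\label{ex}\rm
For $d\ge2$ consider
\[
 X=(x^d-x)\px+\sqrt2\,(y^d-y)\py .
\]
It has $2d$ invariant straight lines in $\C^2$. Its singular points, $d^2$ in $\C^2$ and $d+1$ at infinity, are non--degenerate. It has no rational first integral, because the quotient of its eigenvalues at the origin is irrational. So the threshold in (a.2) has the optimal order for $n\le\sqrt d$, and the one in (b.2) for $n\le d$. \qed
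\end{example}

Theorem \ref{main} says which function is the first integral. For this reason it also applies when a rational first integral is already known.

\begin{corollary}\label{pencil}
Consider a pencil of plane curves of degree $n\ge2$ with irreducible general member. Let $r(\tau)$ be the number of distinct irreducible components of the member with parameter $\tau$. Then the total order of reducibility satisfies
\[
 \sum_\tau\big(r(\tau)-1\big)\le c'\,n^{4/3},
\]
where $c'$ is an absolute constant. In particular, the bound $n^2-1$ is not attained for large $n$.
\end{corollary}

\pf Let $f$ and $g$ generate the pencil. The form $f\,dg-g\,df$ defines a foliation of degree $d$, with $1\le d\le2n-2$, which leaves invariant every component of every member. Let $f_1,\ldots,f_k$ be the components of the members with $r(\tau)\ge2$.

Suppose that $f_i/f_j$ is a first integral, with $i\ne j$. Since the general member is irreducible, $f_i/f_j$ is a non--constant rational function of $f/g$. Its curve of zeros then contains all the components of some member. So $f_i$ is the only component of that member, against the choice of $f_i$. By Theorem \ref{main}(a.2), we conclude that $k=O(n^{4/3})$. \cqd

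\section{Invariant curves counted with multiplicity}\label{s6}

Let $X$ be a polynomial vector field of degree $d\ge1$, and let $\C_l[x,y]$ be the space of polynomials of degree at most $l$. The extactic polynomial $\E_l$ is the Wronskian, with respect to $X$, of a basis of $\C_l[x,y]$. If it vanishes identically, then $X$ has a rational first integral \cite[Theorem 1]{LP}.

\begin{definition}\rm
The {\it multiplicity} $\mu(f)$ of an irreducible invariant curve $f$ of degree $\nu$ is the largest $m$ such that $f^m$ divides $\E_\nu$.
\end{definition}

This is $\mu_{a,\nu}(X,f)$ in the notation of \cite{LP}, and it is the algebraic multiplicity of \cite{CLP}. The first half of the next proof is a local form of the passage from algebraic to infinitesimal multiplicity in \cite{CLP}.

\begin{proposition}\label{high}
Let $f$ be an irreducible invariant curve of degree $\nu$, let $l\ge\nu$, and put $r=\binom{l-\nu+2}{2}$. If $f^m$ divides $\E_\nu$, then $f^{mr}$ divides $\E_l$.
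\end{proposition}

\pf Let $f,v_2,\ldots,v_h$ be a basis of $\C_\nu[x,y]$. The restrictions of $v_2,\ldots,v_h$ to the curve are linearly independent. So their Wronskian $W$ does not vanish at a general point of the curve. Around such a point choose coordinates $(\xi,\eta)$ in which $X=\partial/\partial\xi$ and the curve is $\{\eta=0\}$.

Since $W\ne0$, there are unique holomorphic functions $a_i(\eta)$ such that $F=f+\sum_{i\ge2}a_i(\eta)v_i$ and its first $h-2$ derivatives with respect to $\xi$ vanish on $\{\xi=0\}$. They satisfy $a_i(0)=0$. The Wronskian of $F,v_2,\ldots,v_h$ is $\E_\nu$. Thus $F$ solves a monic linear differential equation of order $h-1$ in $\xi$, with holomorphic coefficients, zero initial conditions and right hand side $\pm\E_\nu/W$. Since $\eta^m$ divides this right hand side, it divides $F$.

Let $G_1,\ldots,G_r$ be a basis of $\C_{l-\nu}[x,y]$, and complete $G_1f,\ldots,G_rf$ to a basis of $\C_l[x,y]$. Replacing each $G_if$ by $G_iF$ is a change of basis whose matrix depends only on $\eta$ and is the identity at $\eta=0$. It multiplies $\E_l$ by a unit, and it makes $r$ columns of the Wronskian divisible by $\eta^m$. \cqd

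\begin{theorem}\label{mult}
Let $f_1,\ldots,f_k$ be distinct irreducible invariant curves of $X$ of degree at most $n$. If
\[
 \sum_j\deg(f_j)\,\mu(f_j)\ge2n(2n+3)(d-1)+8n,
\]
then $X$ has a rational first integral.
\end{theorem}

\pf Otherwise no extactic polynomial vanishes identically. Put $h=\dim\C_{2n}[x,y]=(n+1)(2n+1)$. By Proposition \ref{high},
\[
 \binom{n+2}{2}\sum_j\deg(f_j)\,\mu(f_j)\le\deg\E_{2n}\le h\left(2n+\frac{(d-1)(h-1)}{2}\right).
\]
Since $h<4\binom{n+2}{2}$ and $h-1=n(2n+3)$, this contradicts the hypothesis. \cqd

The coefficient of $d$ here is $4n^2+6n$. In \cite[Theorem 4(b)]{LP} and \cite{P} it is $n(n+1)(n+2)(n+3)/8$, which is larger for every $n\ge4$. Grouping the curves by degree as in the proof of Theorem \ref{main}(a.2), we also see that $\sum_j\mu(f_j)=O(dn)$ when there is no rational first integral.

\section{Final Remarks}\label{s7}

The constant $c$ of Theorem \ref{main} is effective, but the value given by our proof is very large, because of the choice of $R_0$. The theorem improves the earlier criteria in order of magnitude. For small $d$ and $n$ one should use Jouanolou's theorem or Theorem \ref{mult}.

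Theorem \ref{main} counts each curve once, and makes no use of exponential factors. We do not know whether it remains true when the curves are counted with multiplicity.

We do not know either whether $c(d+n)$ curves suffice for arbitrary singular points. This would make the bound in Corollary \ref{pencil} linear, which is the best possible order, since Ruppert \cite{R} constructed pencils with $3(n-1)$ reducible members.

The main open question is whether the dependence on $n$ can be removed. Our results show where a counterexample would have to be found. Fix $\epsilon>0$ and let $d$ be large. If a vector field of degree $d$ without rational first integral has $\epsilon d^2$ irreducible invariant curves, then at least half of them have degree greater than $\epsilon'd^{3/2}$, where $\epsilon'>0$ depends only on $\epsilon$. If its singular points are non--degenerate, the same holds with $\epsilon'd^2$.

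\end{document}
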